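\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}\newcommand{\C}{\mathbb{C}}
\newcommand{\fQ}{\mathbb{Q}}\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sph}{\mathbb{S}}\newcommand{\F}{\mathcal{F}}
\newcommand{\V}{\mathcal{V}}\newcommand{\E}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\G}{\mathcal{G}}
\newcommand{\Av}{\mathrm{Av}}\newcommand{\id}{\mathrm{id}}
\newcommand{\ph}{\mathrm{ph}}\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1.} {\it #2}\par\smallskip}

\begin{document}
\title[Singular Riemannian foliations of spheres]{Singular Riemannian
foliations of spheres whose leaf space has no boundary}
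\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{53C12, 57R30}

\begin{abstract}
We show that a closed singular Riemannian foliation of a round sphere whose
leaf space has no boundary is homogeneous as soon as its slices of dimension
at most $2^{20}$ are homogeneous. Thus minimal inhomogeneous examples, such
as the octonionic Hopf fibration, exist in only finitely many dimensions.
\end{abstract}
\maketitle

\section{Introduction}

A singular Riemannian foliation induces a foliation on each normal space of
a leaf, called the \emph{slice}. It is \emph{homogeneous} if its leaves are
the orbits of a group of isometries, and \emph{orbit-like} if all its slices
are homogeneous. Our aim is the following theorem, in which $\varrho(n)$ is
the Radon--Hurwitz number.

\begin{thm}\label{main}
Let $\F$ be an orbit-like singular Riemannian foliation with closed leaves
of the round sphere $\Sph^{n-1}$, whose leaf space has no boundary. Then at
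least one of the following is true.
\begin{enumerate}
\item[a)] $\F$ is homogeneous.
\item[b)] $n\le 48$.
\item[c)] The horizontal geodesics starting on any given leaf meet a common
leaf at time $\pi/2$. The leaf space has dimension at most $\varrho(n)$, the
principal leaves are $H$-spaces with a rational generator of odd degree
$n/2-1$, and $n\le 2^{20}$.
\end{enumerate}
In particular, $\F$ is homogeneous if $n>2^{20}$.
\end{thm}

Boundary is meant in the sense of Alexandrov spaces: it is the closure of
the strata of codimension one. Closed regular foliations satisfy the
assumptions. For them the work of Gromoll and Grove (\cite{GG}), Wilking
(\cite{W01}), and Lytchak and Wilking (\cite{LW}) shows that the Hopf
fibration $\Sph^{15}\to\Sph^8$ is the only inhomogeneous example; see
\cite{RSW} for the other rank one symmetric spaces. For singular foliations
homogeneity is known in the irreducible polar case of codimension at least
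two (Thorbergsson, \cite{Th}) and for leaves of dimension at most three
(Radeschi, \cite{R12}). Among representations, absence of boundary is the
typical situation (\cite{GL}, \cite{GKW}).

Neither assumption can be dropped. The Clifford foliations of Radeschi
(\cite{R14}, building on \cite{FKM}) are orbit-like, and inhomogeneous in
arbitrarily high dimensions. Joins with the octonionic Hopf fibration give
inhomogeneous examples without boundary.

The theorem has a consequence for arbitrary slices. The point leaves of a
slice form a linear subspace, and we call the foliation on its orthogonal
complement the \emph{reduced slice}. For a foliation of a sphere we also
count the slice at the vertex of the cone, that is, the foliation itself.
An inhomogeneous reduced slice of least dimension is orbit-like. Hence:

\begin{cor}\label{cor}
A singular Riemannian foliation of a round sphere with closed leaves, whose
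leaf space has no boundary, is homogeneous if and only if all its reduced
slices of dimension at most $2^{20}$ are homogeneous.
\end{cor}

We do not claim that the constant is optimal. The octonionic Hopf fibration
shows that it cannot be smaller than $16$.

We now describe the plan of the proof. In Section~\ref{sec:cx} we complexify
$\F$ and prove substitutes for theorems of Kempf--Ness and Luna. In
Section~\ref{sec:deg} an argument of Horrocks shows that $\F$ is homogeneous
unless the complex transverse metric drops to rank two along a hypersurface.
Section~\ref{sec:null} treats the case where this hypersurface is the null
cone, by the monodromy test of Kowalevski and Painlev\'e: the horizontal
geodesics then refocus before time $\pi$. In Section~\ref{sec:other} we show
that in the remaining case the same happens in a slice of at least half the
dimension. In Section~\ref{sec:top} we obtain topological restrictions on
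refocusing foliations. Here we follow \cite{LW} in using a classifying space
for the foliation and the observation of Spanier and Whitehead.

\section{Complexification}\label{sec:cx}

\subsection{Recollection}
Let $\F$ be as in Theorem~\ref{main}, with leaf space $X$. We extend $\F$ by
homotheties to $V=\R^n$. Let $k$ be the maximal leaf dimension and $m=n-k$.
If $m\le2$ the foliation is trivial, so let $m\ge3$. A leaf is
\emph{regular} if it has dimension $k$, and \emph{principal} if in addition
it has no holonomy.

By the slice theorem (\cite{MR}, Theorem A), a tube around a leaf in
$\Sph^{n-1}$ has the form $P\times_G\nu$, where $P$ is a principal bundle
over the leaf, $G\subset \mathsf O(\nu)$ is compact, and the leaves are the
sets $P\times_GGw$. Since $\nu/G$ has no boundary, $G$ has trivial principal
isotropy group (\cite{GL}), so $P$ is diffeomorphic to a principal leaf. A
nontrivial reduced slice has cohomogeneity at least $3$. Thus the singular
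leaves fill a set of codimension at least $4$, and for $m\ge4$ the unit
horizontal bundle over the regular part of the sphere is simply connected.
As all nonprincipal strata of $X$ have codimension at least two, a generic
horizontal great circle meets only principal leaves (\cite{LT}).

Let $A$ be the algebra of complex valued basic polynomials. It is finitely
generated and separates leaves. Averaging over the leaves is an $A$-linear
projection $\Av$ of all polynomials onto $A$ which commutes with the
Laplacian (\cite{LR}; see also \cite{MR2}). Every smooth basic function is a
smooth function of generators of $A$ (\cite{MR}, Theorem B).

Extend the scalar product bilinearly to $V_\C$, and put $s(x)=\la x,x\ra$,
$Q=\{s=0\}$ and $\Gamma(f,g)=\la\nabla f,\nabla g\ra$. For $f\in A$ the
derivation $\Gamma(f,\cdot)$ preserves $A$ and commutes with $\Av$. Let
$\pi\colon V_\C\to Y=\operatorname{Spec}A$ be the projection and
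$Z=\pi^{-1}(\pi(0))\subset Q$. A polynomial which is algebraic over $A$ is
constant on the connected principal leaves, hence basic. Therefore $Y$ is
normal and the generic fiber of $\pi$ is irreducible.

The Zariski closure $\bar N\subset V_\C\times V_\C$ of the set of real pairs
$(x,y)$ with $y$ normal to the leaf through $x$ is irreducible and
$\mathsf{GL}_2(\C)$-invariant. We call the planes spanned by its elements
\emph{horizontal}.

\subsection{Real points}
Call a closed algebraic cone in $V_\C$ \emph{invariant} if it is preserved
by the flows of all $\nabla f$, $f\in A$. The map $\Phi_t=\id+t\nabla f$ is
the flow of the time dependent field $\nabla f_t$, where $f_0=f$ and
$\partial_tf_t=-\frac12\Gamma(f_t,f_t)$. The Taylor coefficients of $f_t$
lie in $A$. Hence $\Phi_t^*$ preserves $A$ and commutes with $\Av$, and
$\Phi_t$ preserves invariant cones. Letting $t\to\infty$ we see that the map
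$\nabla f$ also preserves invariant cones and sends fibers of $\pi$ into
fibers.

\begin{lem}\label{real}
a) If $x\neq0$ is real and $v$ is a real normal vector of its leaf, then
$x+iv\notin Z$.

b) An invariant cone $C\not\subset Z$ meets the fiber of $\pi$ through some
nonzero real point.
\end{lem}

\begin{proof}
Put $z_0=x+iv$. After multiplying $z_0$ by a generic scalar, $v$ is tangent
to the stratum of $x$. Then $v=\nabla f(x)$ for a real $f\in A$. With
$\Phi=\id+i\nabla f$ and $L$ the leaf of $x$, put
\[
F_\lambda(z)=\Av\big(e^{\lambda\la z,\cdot\ra}\big)(\bar z_0)
=\frac1{\operatorname{vol}L}\int_Le^{\lambda\la z,\overline{\Phi(p)}\ra}\,dp .
\]
The homogeneous components of $F_\lambda$ lie in $A$, since $\Av$ is
selfadjoint for the scalar product with reproducing kernel $e^{\la z,w\ra}$.
At $z=z_0$ the phase has real part $|z_0|^2-\frac12|\Phi(p)-z_0|^2$. This
has a unique and nondegenerate maximum at $p=x$, which is a critical point
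of the phase. By Laplace's method, as $\lambda\to\infty$,
\[
|F_\lambda(z_0)|\to\infty,\qquad
\nabla F_\lambda(z_0)/\lambda F_\lambda(z_0)\to\bar z_0 .
\]
The first limit proves a). The second shows that $\bar z_0$, and hence $x$,
has the form $\nabla g(z_0)$ with $g\in A$.

The points $x+iv$ as in a), together with their multiples, form a closed
cone $\mathcal K$. By a), $\pi|_{\mathcal K}$ is proper. A point $z_0$ of
least Hermitian norm in a generic fiber satisfies $(z_0,\bar z_0)\in\bar N$,
so it lies in $\mathcal K$. Hence $\mathcal K$ meets every fiber. Given
$z\in C\setminus Z$, choose $z_0\in\mathcal K$ in its fiber, and $x,g$ as
above. Then $\nabla g(z)\in C$ lies in the fiber of $x$.
\end{proof}

\subsection{The vertical sheaf}
Let $\V$ be the sheaf of vector fields on $V_\C$ annihilating $A$. Let $R$
be the set of points outside $Z$ at which $\V$ is a subbundle of the tangent
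bundle, and $S=V_\C\setminus R$. On $R$ we have a regular holomorphic
foliation. Put $H_x=\V_x^\perp$ and $K_x=H_x\cap x^\perp$. The total space
$N$ of $H$ is the part of $\bar N$ over $R$. The form $\Gamma$ descends to a
quadratic Hamiltonian on the cotangent bundles of the local leaf spaces,
which corresponds to the form $s$ on $H$ and may be degenerate. Horizontal
lines project to trajectories of $\Gamma/2$. We denote the corresponding
Hamiltonian for the complex sphere $\{s=1\}$ by $\Lambda$.

For $y\in H_x$ and $u\in\V_x$, let $\tau_x(y)u$ be the derivative in the
direction $u$ of the basic horizontal field extending $y$. It is linear in
$y$, its vertical part at a real point is symmetric, and $\tau_x(x)=\id$.
Generically $\tau_x(y)\V_x=\V_y$. If $\tau_x(y)$ is injective, then the
second projection $N\to V_\C$ is a submersion at $(x,y)$. If also $y\notin
Z$, it follows that $y\in R$ and $\V_y=\tau_x(y)\V_x$.

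For real $x,v$ the map $\tau_x(x+tv)$ has a kernel only if $t$ is real and
$x+tv$ lies on a singular leaf. Therefore \emph{a generic horizontal plane
meets $S$ only at $0$}. In particular, $S\subset V_\C$ and $\{(x,y)\in N:y\in
S\}\subset N$ have codimension at least two.

\begin{lem}\label{free}
The sheaf $\V$ is locally free outside $Z$. Near a real point $y\ne0$, the
foliation is holomorphically the product of the leaf and the complexified
slice, by a chart tangent to the identity at $y$.
\end{lem}

\begin{proof}
Let $L$ be the leaf of $y$, let $L_\C$ be its Zariski closure, and put
$f=\frac12d(\cdot,L)^2$. Near $L$ this is analytic and a smooth function of
generators of $A$. Thus its Taylor series is the pull-back of a formal
function on $Y$. The germ of $Y$ at $\pi(y)$ is irreducible and its
dimension is the generic rank of $\pi$. In this situation a formal function
with convergent pull-back is convergent (Gabrielov, \cite{Ga}). So $f$
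extends to $U=\pi^{-1}(O)$ as the pull-back of a holomorphic function on a
connected neighborhood $O$ of $\pi(y)$. The set $U$ is connected, since $Y$
is normal and the generic fiber is irreducible.

Near $L$ the map $q=\id-\nabla f$ is the nearest point projection. By
analytic continuation it is a retraction of $U$ onto $L_\C$, and its
differential is symmetric. Hence $L_\C$ is smooth with nondegenerate normal
spaces. Restrict generators of $A$ to the affine normal space at $p\in
L_\C$. Their homogeneous components form a tensor $T_p$, defined up to the
complex orthogonal group. By the slice theorem, the $T_p$ with $p$ real lie
in a single orbit. This orbit is closed, being the orbit of a real vector
(\cite{KN}). As $L$ is Zariski dense, it contains all $T_p$.

Thus near every $p\in L_\C$ there is a holomorphic orthonormal frame of the
normal bundle in which $T$ is constant. In the resulting chart $\V$ is the
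sum of $TL_\C$ and the vertical sheaf of the slice. The latter is freely
generated by the Lie algebra $\mathfrak g$ of $G$, because $\mathfrak g_\C$
acts freely on the punctured generic horizontal plane, hence outside
codimension two.

The set where $\V$ is not locally free is an invariant cone. If it were not
contained in $Z$, it would meet such a set $U$ by Lemma~\ref{real}. It is
preserved by $q$, so it would meet $L_\C$, which we have just excluded.
\end{proof}

\section{The transverse metric degenerates}\label{sec:deg}

\begin{lem}\label{horrocks}
If $Z\cap H_x$ has codimension at least $3$ in $H_x$ for generic $x$, then
$\F$ is homogeneous.
\end{lem}

\begin{proof}
We argue as in \cite{Ho}. Let $E\subset V_\C\otimes\cO(1)$ be the sheaf on
$\PP(V_\C)$ of vertical fields homogeneous of degree one. A generic
projective plane $\Pi\subset\PP(H_x)$ misses $Z$, so $E$ is locally free
near $\Pi$. The map $\tau_x$ trivializes $E|_\Pi$ outside a finite set,
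hence everywhere. Since $H^1(\Pi,\cO(-j))=0$, the $k$ trivializing sections
extend to all infinitesimal neighborhoods of $\Pi$. A section of $\cO(1)$ on
the formal neighborhood of $\Pi$ is a linear form. So we obtain $k$
generically independent linear vector fields annihilating $A$. They
annihilate $s$, and are therefore skew. Thus the connected group of
isometries preserving each leaf is transitive on generic leaves, and by
continuity on all leaves.
\end{proof}

\begin{lem}\label{divisor}
If $\F$ is inhomogeneous and $m\ge5$, there is an irreducible conical
hypersurface in $V_\C$ along which $s|_{H_x}$ has rank at most $2$.
\end{lem}

\begin{proof}
Suppose not, and put $M=\{(x,z)\in N:z\in Q\cap R\}$. By
Lemma~\ref{horrocks}, for generic $x$ the set $Z$ contains a divisor of the
quadric cone $Q\cap H_x$. A quadric cone of rank at least $5$ is factorial,
also over the function field of $V_\C$. So the union of these divisors is
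cut out by a form $\beta(x,z)$ of positive degree in $z$, rational in $x$.

No zero or pole of $\beta$ on $M$ dominates $R$. All nonempty fibers of
$M\to R$ have dimension $m-1$, since $H_x$ is not isotropic for $x\notin Z$.
By assumption they are reduced and irreducible outside codimension two.
After multiplying $\beta$ by a rational function of $x$ we may thus assume
that it has neither zeros nor poles on $M$.

On the other hand, by the symmetry of $\bar N$, the variety $M$ is the
complement of a set of codimension at least two in the vector bundle
$H|_{Q\cap R}$. Hence $\beta$ extends without zeros to this bundle, and so
depends on $z$ alone. Then $(x,v)\mapsto\beta(x+iv)$ is a nowhere vanishing
function on the unit horizontal bundle over the regular part of
$\Sph^{n-1}$. It has nonzero winding number along a generic horizontal great
circle. But this bundle is simply connected.
\end{proof}

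\section{Geodesics near the null cone}\label{sec:null}

We say that $\F$ \emph{refocuses at time $\theta$} if the unit speed
horizontal geodesics starting at any principal point of $\Sph^{n-1}$ lie in
a common leaf at time $\theta$. We call $\F$ \emph{refocusing} if this
happens for some $\theta\in(0,\pi)$.

On the local leaf space at a point of $Q\cap R$ we use the normal form
familiar from asymptotically hyperbolic geometry. By the Cauchy--Kowalevski
theorem there are coordinates $s,\varphi,y_1,\dots,y_{m-2}$, with $\varphi$
nonvanishing and homogeneous of degree two, the $y_i$ of degree zero, and
$\Gamma(\varphi,\varphi)=\Gamma(\varphi,y_i)=0$. They are determined by
their restrictions to $Q$. With $\rho=s/\varphi$,
\begin{equation}\label{normal}
\Gamma=4sp_s^2+8\varphi p_sp_\varphi+\frac1\varphi\sum_{i\ge1}\rho^{i-1}h_i,
\qquad \Lambda=-4\rho^2p_\rho^2+\sum_{i\ge1}\rho^ih_i .
\end{equation}
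Here $h_i=h_i(y,\eta)$ is quadratic in the momenta $\eta$ of $y$. For $z\in
Q\cap R$ we have $K_z=\{p_\varphi=0\}$, and $s|_{K_z}=h_1/\varphi$. The rank
of $s|_{H_z}$ is $2+\operatorname{rank}h_1$. By a \emph{first integral} of
$h_1$ we mean a nonconstant local function of $y$ whose differential lies
everywhere in the kernel of $h_1$.

\begin{lem}\label{painleve}
If $\F$ is not refocusing, then $h_1$ has no first integral. In particular,
$h_1\ne0$.
\end{lem}

\begin{proof}
First, $\Lambda$ is not a series in $\rho^J$ with $J\ge2$. Suppose it is. A
complex unit speed horizontal great circle tends to a point of $Q$ as
$w=e^{2it}\to0$, and $\rho/w$, $y$, $\eta$ are holomorphic in $w$. With
$\rho$ as independent variable, Hamilton's equations for $y$, $\eta$ and
$\log(\rho/w)$ are regular at $\rho=0$, and invariant under multiplication
of $\rho$ by $e^{2\pi i/J}$. Hence increasing $t$ by $\pi/J$ replaces
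$(\rho,y)$ by $(e^{2\pi i/J}\rho,y)$, whatever the direction of the circle.
By analytic continuation $\F$ refocuses at time $\pi/J$, a contradiction.

At a generic point of $Q$ the map $\pi$ is a submersion, so our chart is a
chart of $Y$. A scalar $\zeta$ stabilizing the generic point of $\pi(Q)$
fixes $\varphi$ and $y$ by uniqueness, multiplies $\rho$ by $\zeta^2$, and
preserves $\Lambda$. By the first paragraph $\zeta^2=1$. Thus $(\rho,y)$ is
a chart of $\operatorname{Proj}A$. A great circle maps meromorphically to
$\operatorname{Proj}A$. Consequently, \emph{along any trajectory of
$\Lambda/2$ in the chart, $\rho$ and $y$ are single valued functions of
complex time.}

We apply this to trajectories with $\Lambda=1$, $\rho=\delta u$ and
$\delta\to0$, dividing the components of $\eta$ by positive powers of
$\delta$ in such a way that $\sum\rho^ih_i$ tends to a polynomial $U(u)$. In
the limit $y$ and the rescaled momenta $\hat\eta$ are constant, and
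\[
\dot u^2=4u^2\big(U(u)-1\big).
\]
Near a point $t_0$ where it becomes infinite, $u$ behaves like
$(t-t_0)^{-2/\deg U}$. Following the trajectory around $t_0$ we conclude
that $\deg U\le2$.

\smallskip\noindent{\bf Case 1.} $h_1=0$. Let $h_j$ be the first nonzero
term and $\eta=\delta^{-j/2}\hat\eta$. Then $U=h_ju^j$, so $j=2$. Let $l$ be
the first odd index with $h_l\neq0$; it exists by the first paragraph. Put
$W=(\sum\delta^{i-2}u^ih_i(y,\hat\eta)-1)^{1/2}$. The equations read
\[
\frac{dt}{du}=\frac1{2uW},\qquad
\frac{dy}{du}=\frac{\delta}{2u}\,\frac{\partial W}{\partial\hat\eta},\qquad
\frac{d\hat\eta}{du}=-\frac{\delta}{2u}\,\frac{\partial W}{\partial y}.
\]
For $\delta=0$ the function $u(t)$ maps an annulus around $t_0$ injectively
onto a neighborhood of a large circle. By single valuedness this persists
for small $\delta$. So the increment $T$ of $t$ along the circle vanishes.

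Start at opposite points of the circle, with the same $y$, $\hat\eta$ and
the same leading value of $W$. If all odd terms were absent, the
substitution $u\mapsto-u$ would exchange the two solutions, and the two
values of $T$ would agree. The odd terms change them by
\[
\pm\frac{\delta^{l-2}h_l}4\oint\frac{u^{l-1}\,du}{(h_2u^2-1)^{3/2}}
+O(\delta^{l-1}).
\]
For odd $l\ge3$ the integrand has a nonzero residue at infinity. This is a
contradiction.

\smallskip\noindent{\bf Case 2.} $h_1\ne0$ has a first integral. We may take
it to be $y_1$. Write $y=(y_1,y')$, $\eta'=\delta^{-1/2}\hat\eta'$ and
$\eta_1=\delta^{-\lambda}\hat\eta_1$, with $\lambda$ maximal such that
$\sum\rho^ih_i$ stays bounded. We have $1\le\lambda<\infty$, since $h_1$
does not involve $\eta_1$ while $\Lambda$ does. Then $\deg U\ge2$, so
$U=h_1u+\tilde hu^2$, where $\tilde h\ne0$ is affine in $\hat\eta'$. Around
$t_0$, the increment of $y'$ is to leading order a nonzero multiple of
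\[
\delta^{1/2}\frac{\partial}{\partial\hat\eta'}\oint\sqrt{U-1}\,\frac{du}u
=\pm\pi i\,\delta^{1/2}\frac{\partial}{\partial\hat\eta'}
\Big(h_1\tilde h^{-1/2}\Big).
\]
This is not identically zero, because $h_1$ is a nonzero quadratic form in
$\hat\eta'$. Again we have a contradiction.
\end{proof}

\section{Otherwise a large slice refocuses}\label{sec:other}

\begin{prop}\label{split}
Let $\F$ be inhomogeneous and not refocusing, with $m\ge5$. Then
$V=V_1\oplus V_2$ with $\dim V_2\le\dim V_1$, and $V_1$ carries a
homogeneous refocusing foliation of codimension $m-1$ whose leaf space has
no boundary.
\end{prop}

By Lemma~\ref{painleve}, the hypersurface in Lemma~\ref{divisor} is not $Q$.
Let $\E$ be its union with its complex conjugate, and let $\eps$ be a real
reduced equation of $\E$. The idea is to show that $\eps$ is essentially a
quadratic form, by studying its zeros on horizontal null lines.

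\step{1}{The polynomial $\eps$ has no real zeros besides $0$, and it is
basic. At each $x\in\E\setminus Q$ there is $f\in A$ with $\nabla f(x)\perp
x$ and $s(\nabla f(x))\ne0$.}

Let $y\in\E$ be real and nonzero. It is singular, since $s|_{H_y}$ is
nondegenerate at real regular points. Take a generic real horizontal plane
$\ell$ in the reduced slice at $y$. The tangent cone of $\E$ at $y$ contains
a nonzero point of $\ell_\C$. By the product chart of Lemma~\ref{free} there
are points of $\E\cap R$ tending to $y$ whose horizontal spaces converge to
a space containing $\C y\oplus\ell_\C$. On this subspace $s$ has rank $3$, a
contradiction. So $\eps$ has even degree $2b$, and we may assume $\eps>0$ on
$\Sph^{n-1}$.

The set $\E\cap R$ is a union of local leaves. Hence, for real $f\in A$, the
roots $t$ of $\eps(x+t\nabla f(x))$ do not change as $x$ moves in a generic
real leaf. Thus $\eps(x+t\nabla f(x))/\eps(x)$ is basic, and
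$\eps/\Av(\eps)$ is constant along horizontal geodesics. Any two points of
the sphere are joined by a broken horizontal geodesic (\cite{W07}), so
$\eps$ is basic.

If the last claim failed at $x$, all fields $\Gamma(f,\cdot)$ on $Y$ would
be tangent to the $\C^*$-orbit of $\pi(x)$. The preimage of its closure
would be an invariant cone in $\E$, contradicting Lemma~\ref{real}.

\step{2}{Among the pairs $(v,x)\in N$ with $x\in S\setminus Z$, those with
$s(x)=\la x,v\ra=0$ have codimension at least $4$ in $N$. Those with
$s(x)\neq0$ and $\eps(x)=s(v)=\la x,v\ra=0$ have codimension at least $5$.}

Let $C$ be a component of $\{x\in S\}$ which does not lie over $Z$. It has
codimension at least $2$. The flows of the fields $\nabla f$ preserve $S$,
and their cotangent lifts preserve $\bar N$. So the points $x$ occurring in
$C$ are dense in an invariant cone. By Lemma~\ref{real} and Step 1, neither
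$s(x)$ nor $\eps(x)$ vanishes identically on $C$. The components of their
zero sets are locally invariant under the translations $v\mapsto v+\nabla
f(x)$. On each orbit of these translations $\la x,v\ra$ is nonconstant, as
$x\notin Z$. If $x\in\E\setminus Q$, then by Step 1 the equations $\la
x,v\ra=s(v)=0$ have codimension two in the orbit. Both claims follow.

\smallskip
Let $\Omega$ be the set of pairs $(v,x)$ with $v\in Q\cap R$, $x\in K_v$ and
$s(x)\eps(v)\neq0$. It is nonempty since $h_1\ne0$, and has codimension two
in $N$.

\step{3}{For $(v,x)\in\Omega$ we have
$\eps(x+tv)=\eps(v)\prod_{i=1}^b(t-t_i)^2$ with pairwise distinct $t_i$.}

We may assume $s(x)=1$. Then $x+tv$ is a geodesic of the complex sphere with
$\Lambda=0$. Suppose it meets $\E$ at a point of $R$. Near that point
$\Lambda$ has rank exactly one along $\E$, by Step 1. So
$\Lambda=p^2+\eps\gamma$, with $p$ linear and $\gamma$ quadratic in the
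momentum $\eta$. At the intersection $p(\eta)=0$, the velocity in the leaf
space vanishes, and
\begin{equation}\label{accel}
\dot\eta=-\tfrac12\gamma(\eta)\,d\eps,\qquad
\ddot\eps=-\tfrac12\gamma(\eta)\,p(d\eps)^2 .
\end{equation}
If $\gamma(\eta)=0$, we are at an equilibrium. If $p(d\eps)=0$, the
hyperplane $\{p=0\}$ of this one cotangent space is invariant under the
flow. In both cases $\eps$ would vanish on the whole line, whereas
$\eps(v)\ne0$. Thus the root is exactly double.

By Step 2, the pairs whose line meets $\E\cap S$ have codimension at least
two in $\Omega$. So $\eps(x+tv)/\eps(v)$ is the square of a monic
polynomial, whose discriminant has no zeros outside codimension two. It
therefore has no zeros on $\Omega$.

\step{4}{For generic $v\in Q$, the form $s|_{K_v}$ has rank at least $3$,
and $t_i-t_j=c_{ij}(v)\sqrt{s(x)}$.}

On an affine line in $K_v$ where $s$ is a nonzero constant, $t_i-t_j$ is an
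unramified algebraic function without zeros or poles, hence constant. If the
rank is at least $3$, such lines connect the quadric $\{s=1\}\subset K_v$,
and the formula follows.

Rank one would give a first integral of $h_1$. Suppose the rank is two, so
that locally $h_1=l_1l_2$. Let $w\in K_v$ have coordinates $p_s=p_\varphi=0$
and $\eta=\omega\in\ker h_1$. The differences $t_i-t_j$ are constant on
$x+\C w$. By homogeneity $\eps(v+tw)=\eps(v)(1+ct)^{2b}$, and $c=0$ since
$w\perp H_v$. By \eqref{normal}, the second derivative of $\eps(v+tw)$ at
$0$ is a nonzero multiple of $h_2(\omega)$. Hence $h_2(\omega)=0$, and $w$
defines an equilibrium of $\Gamma/2$.

The linearized flow at this equilibrium preserves $\{ds=dp_\varphi=0\}$.
There it multiplies $dl_1$ by $\exp(t\{l_1,l_2\}(\omega)/2\varphi)$. But in
coordinates taken from $A$, the position and momentum of a horizontal line
are rational in $t$ and in the initial data, so the linearized flow is
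rational in $t$. Thus $\{l_1,l_2\}$ vanishes on $\ker h_1$. Since
$m-2\ge3$, the Frobenius theorem yields a first integral of $h_1$,
contradicting Lemma~\ref{painleve}.

\step{5}{Up to affine maps of $\C$, the set $\{t_1,\dots,t_b\}$ does not
depend on $(v,x)\in\Omega$.}

We may assume $b\ge3$. Let $D\subset Q$ be the union of the divisors along
which $h_1=0$. It is defined by one equation, since $Q$ is factorial. The
ratios $c_{ij}/c_{12}$ are algebraic functions of $v$, of degree zero and
constant on local leaves. By Step 3 they are unramified, finite and nonzero
on the image of $\Omega$. This image has a complement of codimension at
least two in $Q\setminus(\E\cup D)$, because no component of $S$ outside $Z$
lies in $Q$. By purity and Hartogs' theorem they have these properties on
all of $Q\setminus(\E\cup D)$.

Let $v$ be generic and let $x\in K_v\setminus\C v$ be null. By Step 4,
$\eps$ vanishes on only one line $\C x_0$ in the plane spanned by $v$ and
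$x$. So $v+\C x_0$ misses $\E$, and hence $Z$. We claim that it also misses
$D$. Otherwise it contains $w\in D\setminus Z$. The pairs $(v',w')\in N$
with $w'\in D$ and $\la v',w'\ra=0$ have codimension at most $3$. By Step 2,
$(v,w)$ is a limit of such pairs with $w'\in R$. In the chart at $w'$ the
set $\{s=p_\varphi=0,\ y=y(w')\}$ is invariant under the flow of $\Gamma$,
since $h_1$ vanishes there. So the line $w'+\C v'$, and with it $v'$, lies
in the closure of $\{h_1=0\}$. The same then holds for $v$, contrary to
genericity.

The ratios are therefore constant on $v+\C x_0$. As the null vectors span
$K_v$, their differentials lie in $\ker h_1$. By Lemma~\ref{painleve} they
are constant.

\step{6}{On the complex sphere, $\eps$ and $\Lambda(d\eps)$ are
algebraically dependent.}

It suffices to find, locally, a nonconstant function $\xi$ of $\eps$ which
is affine along horizontal null lines. Indeed, the Hessian of $\xi$ on the
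leaf space is then a multiple of the metric, so $d\Lambda(d\xi)\wedge
d\xi=0$. For $b=1$ take $\xi=\sqrt\eps$.

Let $b\ge2$ and let $p_0$ be a polynomial with the configuration of roots
from Step 5. Fix a generic $x$. For null $v\in K_x$ write
\[
\eps(x+tv)=\eps(x)\big(1+a_1(v)t+\dots+a_b(v)t^b\big)^2 .
\]
The $a_j$ are polynomials, and $a_1$ is a nonisotropic linear form. The null
vectors with $a_1=1$ form a smooth affine quadric of dimension $m-3\ge2$,
which is connected by affine lines. The bracket maps this quadric to the
closure of the irreducible curve
\[
\xi\longmapsto p_0\big(\xi+t\,p_0(\xi)/p_0'(\xi)\big)\big/p_0(\xi)
\]
in the space of polynomials in $t$. This closure contains the limit
$(1+t/b)^b$ as $\xi\to\infty$. If the map were nonconstant, it would be
nonconstant on an affine line, hence surjective. On a divisor of vectors $v$
we would then have $\eps(v)\neq0$ and a root of multiplicity $2b$. By Step 2
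some of these $v$ lie in $R$, contradicting Step 3.

So the map is constant. Hence there are local basic functions $\xi$ and $c$
such that $\eps(x+tv)=c(x)\,p_0(\xi(x)+\lambda t)^2$ for null $v\in K_x$,
where $\lambda=\lambda(x,v)$. Replacing $x$ by $x+t'v$, we see that $\xi$ is
affine and $c$ is constant along null lines. Thus $c$ is constant and $\xi$
is as required.

\step{7}{There is a basic quadratic form $F$ with exactly two eigenvalues,
such that $\E$ contains a level set of $F$ on the complex sphere.}

The regular functions on the complex sphere which are algebraic over
$\C[\eps]$ form an integrally closed algebra. Restriction to a suitable line
embeds it in $\C[t]$. So it equals $\C[F]$ for a real basic function $F$.
Choose $c$ such that $F-c$ divides $\eps$. By Step 6, $\Lambda(dF)$ has a
constant value $\kappa$ on $\{F=c\}$, and $\kappa\neq0$ by \eqref{accel}.

Let $g$ be the degree of $F$. On a generic horizontal great circle $F-c$ is
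a Laurent polynomial in $w=e^{it}$ with $2g$ roots $w_\mu$. Since $\Lambda$
has rank one on $\E$, we have $\dot F=\pm\sqrt\kappa$ at each root. The
residue theorem for $w^jdt/(F-c)$ gives $\sum\pm w_\mu^j=0$ for $|j|<g$.
Thus there are $g$ roots of each sign, and the two sets have equal power
sums for $|j|<g$. The two monic polynomials with these roots must then have
the form $w^g-c_\pm$. Hence $F$ involves only the frequencies $0,\pm g$.

It follows that $F'''=-g^2s(v)F'$ along every horizontal geodesic with
velocity $v$. On null lines $F$ thus has degree at most two. Their
directions are dense in $Q$, so $g\le2$. A linear basic function would give
a point leaf in the sphere, and then $\F$ would be homogeneous. So $F$ is a
quadratic form. It has two eigenvalues, since $\Lambda(dF)$ is a function
of $F$.

\begin{proof}[Proof of Proposition~\ref{split}]
We may assume $V=V_1\oplus V_2$ and $F=|x_1|^2$. The algebra $A$ is
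bigraded, being invariant under $\nabla F$. So
\[
\Lambda=\Lambda(dF)\,p_F^2+\gamma_1/F+\gamma_2/(1-F),
\]
where $\gamma_i$ is the form induced by the $i$-th factor on the leaf space
of the product $\Sph(V_1)\times\Sph(V_2)$ of unit spheres. As $\Lambda$ has
rank one on $\{F=c\}$, we get $\gamma_1=\lambda\gamma_2$ with
$\lambda=c/(c-1)\neq1$. Both forms are semidefinite, so we may assume
$\lambda>1$.

A basic function on one of the spheres $\Sph(V_i)$ is annihilated by one of
the $\gamma_j$, hence by both. So both spheres are leaves. The slice along
each is a homogeneous foliation of the other summand, of codimension $m-1$.
The resulting leaf space $X_i$ of $\Sph(V_i)$ has cometric $\gamma_i$. Thus
generic geodesics of $X_1$ and $X_2$ have the same Jacobi equation, up to
rescaling time by $\sqrt\lambda$. All conjugate points at time $\pi$ have
full multiplicity, so $X_1$ refocuses at time $\pi/\sqrt\lambda$.

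On a generic geodesic of $X_i$, conjugate points are the focal points of a
principal leaf. Their number in $(0,\pi]$ is therefore $\dim V_i-2$. Hence
$\dim V_2\le\dim V_1$.
\end{proof}

\section{Topology}\label{sec:top}

Let $L$ be a principal leaf. In this section $\F$ may be homogeneous.

\subsection{The classifying space}

\begin{lem}\label{hspace}
The leaf $L$ is an $H$-space. Suppose that all slices $(G,\nu)$ satisfy
$\operatorname{rank}G\le r$ and $\dim\nu\le2d$. Then the exterior algebra
$H^*(L,\fQ)$ has at most $r+1$ generators, and at most one of them has
degree greater than $4d$.
\end{lem}

\begin{proof}
By Lemma~\ref{free}, $\V$ is a Lie algebroid over $\Sph^{n-1}$ whose anchor
is injective on a dense set. By Debord (\cite{De}) it is integrated by a
unique Lie groupoid $\G$ with connected source fibers in which every local
section of both source and target consists of units. Over a tube
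$P\times_G\nu$ the groupoid $(P\times P\times\nu)/G$ has these properties,
so it is the restriction of $\G$. Thus the source map is a fiber bundle with
fiber $L$. The classifying space $\hat X=B\G$ is therefore simply connected
and fits into a homotopy fibration
\[
L\to\Sph^{n-1}\to\hat X .
\]
For regular foliations this is the fibration of Haefliger used in \cite{LW}.
The first map is null homotopic, so $L$ is an $H$-space (\cite{SW}) and
$\pi_j(\hat X)\otimes\fQ=(\pi_j(\Sph^{n-1})\oplus\pi_{j-1}(L))\otimes\fQ$.
The minimal model of $\hat X$ has just one odd generator, and it has the
highest degree. Hence $H^{\mathrm{even}}(\hat X,\fQ)$ is a polynomial ring
modulo at most one relation, with a variable of degree $a+1$ for each
generator of degree $a$ of $H^*(L,\fQ)$.

The Leray sheaves of $\hat X\to X$ are constructible, with stalks
$H^*(BG,\fQ)$. So the Krull dimension is at most $r$, as in \cite{Qu}. This
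proves the bound on the number of generators.

Let $\G_p$ be the manifold of chains of $p$ arrows, with objects
$x_0,\dots,x_p$. The face maps induce quasi-isomorphisms between the
complexes $\bigoplus_ix_i^*\V\to T\G_p$. These complexes thus define a
virtual vector bundle on $\hat X$, its tangent bundle, which restricts to
$\nu-\mathfrak g$ on each $BG$. Let $\ph_j\in H^{4j}(\hat X,\fQ)$ be the
components of its Pontryagin character.

We claim that each $H^*(BG,\fQ)$ is finite over $\fQ[\ph_1,\dots,\ph_d]$.
Otherwise these classes have a common zero $\xi\neq0$ in a complex Cartan
subalgebra. There are at most $d$ pairs of weights $\pm\lambda$ of $\nu$ and
at most $d$ pairs of roots $\pm\alpha$. The numbers $\lambda(\xi)^2$ and
$\alpha(\xi)^2$ have the same first $d$ power sums, so equally many of them
are nonzero. Let $T$ be the smallest torus whose complexified Lie algebra
contains $\xi$. Then the parts of $\nu$ and $\mathfrak g$ on which $T$ acts
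nontrivially have equal dimension. This remains true if we pass to the
isotropy group $G_w$ and the slice at a generic point $w\in\nu^T$. In that
slice all $T$-fixed vectors are fixed by $G_w^0$. So the reduced slice has
dimension less than $\dim G_w$, although the principal isotropy group is
trivial. This proves the claim.

By the Leray spectral sequence, $H^*(\hat X,\fQ)$ is finite over
$\fQ[\ph_1,\dots,\ph_d]$. If two variables had degree greater than $4d$,
setting all others equal to zero would kill these classes and leave a ring
of infinite dimension.
\end{proof}

\subsection{Refocusing foliations}
The next proof uses convolution of sheaves with balls, a simple instance of
the sheaf quantization of the geodesic flow (\cite{GKS}).

\begin{lem}\label{period}
If $\F$ is refocusing and $m\ge4$, then it refocuses at time $\pi/2$, and
$H^*(L,\fQ)$ has a generator of degree $n/2-1$.
\end{lem}

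\begin{proof}
Refocusing at time $\theta$ defines a $1$-Lipschitz map on the principal
part of $X$, hence a map $\iota\colon X\to X$. It satisfies
$\iota(\gamma(t))=\gamma(t\pm\theta)$ for all projected horizontal
geodesics, so it is an isometric involution. The refocusing times form a
discrete group containing $\pi$. Let $\theta=\pi/J$, $J\ge2$, be its
generator. The map $\iota$ preserves principal leaves. It also preserves
regular leaves, since a nontrivial slice with flat quotient would be polar
and have boundary. Put $L'=\iota(L)$.

Along every unit normal geodesic of a regular leaf, the focal point at time
$\theta$ has multiplicity exactly $m-2$. So the principal directions with
focal distance in $(0,\theta]$ form a vector bundle of some rank $e$ over
the unit horizontal bundle of the regular part. This bundle is orientable,
its base being simply connected. Transverse Jacobi fields vanish at time $0$
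if and only if they vanish at time $\theta$. Counting focal points in
$(0,\pi]$ along a generic geodesic, we get $Je=n-2$.

For $y\in\Sph^{n-1}$ let $L(y,a)$ be the intersection of $L$ with the closed
ball $B(y,a)$. If $y\notin L'$, then $\theta$ is a regular value of
$d(y,\cdot)|_L$. Hence the diffeomorphism type $L_0$ of $L(y,\theta)$
depends neither on $y\notin L'$ nor on the principal leaf $L$. By Morse
theory $L_0$ has cells of dimension at most $e-(m-2)\le e-2$ only. If
$y\notin L'$ is close to $y_0\in L'$, exactly one critical value lies
slightly above $\theta$. It belongs to a single nondegenerate critical point
of index $e$. So $L(y_0,\theta)$ arises from $L(y,\theta)$, up to homotopy,
by attaching an $e$-cell.

Consider the projection of $W=\{(x,z)\in L\times\Sph^{n-1}:d(x,z)\le\theta\}$
to the sphere. By the above, its Leray sheaves are the constant sheaves
$H^j(L_0,\fQ)$ for $j<e$, and the constant sheaf $\fQ$ on $L'$ for $j=e$.
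For generic $y$ and $a\le\pi-\theta$, the part of $W$ over $B(y,a)$ projects
onto $L(y,\theta+a)$ with contractible fibers. The Leray spectral sequence
over $B(y,a)$ degenerates. For Poincar\'e polynomials it gives
\[
\mathsf P\big(L(y,\theta+a)\big)
=\mathsf P(L_0)+t^e\,\mathsf P\big(L'(y,a)\big).
\]
Let $a_i$ be the degrees of the generators of $H^*(L,\fQ)$; they are odd.
Iterating the formula, we obtain
\[
\prod_i(1+t^{a_i})=\mathsf P(L)=\mathsf P(L_0)\,\frac{1-t^{n-2}}{1-t^e}.
\]
A primitive $(n-2)$-th root of unity $\omega$ is thus a zero of some
$1+t^{a_i}$. Since $a_i<n-2$, we have $2a_i=n-2$. Then $\omega^2$ has odd
order and is not a zero of the left side. So $\omega^{2e}=1$ and $J=2$.
\end{proof}

\begin{lem}\label{hurwitz}
If $\F$ refocuses at time $\pi/2$, then $m-1\le\varrho(n)$.
\end{lem}

\begin{proof}
Let $x\in\Sph^{n-1}$ be principal, and work with real subspaces, so that
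$V=\R x\oplus K_x\oplus\V_x$. For $v\in K_x$ let $B_v$ and $C_v$ be the
components of $\tau_x(v)$ in $\V_x$ and in $K_x$. The latter takes values in
$v^\perp$. Define
\[
T_v(\alpha x+w+u)=\la v,w\ra x+(\alpha v+C_vu)+(C_v^*w+B_vu).
\]
This is linear in $v$. Let $|v|=1$. The unit sphere of $K_x$ lies in the
principal leaf through $v$, whose tangent space is $\tau_x(v)\V_x$. So $C_v$
maps $\ker B_v$ onto $K_x\cap v^\perp$.

If $T_v(\alpha x+w+u)=0$, then $\alpha=0$, $C_vu=0$ and $w\perp v$. Pairing
the last component with $\ker B_v$ gives $w=0$. Hence $\tau_x(v)u=0$ and
$u=0$. Thus $T$ is a nonsingular bilinear map $\R^{m-1}\times\R^n\to\R^n$,
and the claim is Adams' theorem (\cite{Ad}).
\end{proof}

\section{Final Remarks}

We can now collect the pieces. Let $\F$ be inhomogeneous.

If $m\le4$, every nontrivial reduced slice has cohomogeneity $3$. Its unit
sphere then has no singular orbits, so its group has rank one. By
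Lemma~\ref{hspace}, $L$ is a finite $H$-space of rank at most two. Such a
space has dimension at most $14$ (\cite{Br}, \cite{MNT}, \cite{Hu}), so
$n\le18$.

Let $m\ge5$ and let $\F$ not be refocusing. We apply Lemma~\ref{period} to
the homogeneous foliation of Proposition~\ref{split}. Its principal leaf is
a compact Lie group with a generator of degree $a=\frac12\dim V_1-1$ and of
dimension less than $2a$. A simple factor of rank $l$ and Coxeter number $h$
carrying this generator satisfies $l(h+1)<2a\le4h-2$. So $l\le3$, $h\le6$
and $a\le11$. Hence $\dim V_1\le24$ and $n\le48$.

Finally, let $m\ge5$ and let $\F$ be refocusing. By Lemmas~\ref{period} and
\ref{hurwitz} it only remains to bound $n$. Put $r=m-1\le\varrho(n)$. Each
slice $(G,\nu)$ has cohomogeneity $r$ and trivial principal isotropy group,
so $\operatorname{rank}G\le r$ (\cite{Pu}). Therefore $\dim G\le4r^2$ and
$\dim\nu\le4r^2+r$. We apply Lemma~\ref{hspace} with $d=2r^2+r$. The
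generator of degree $n/2-1$ is the largest one, since $k<n-2$. So $k\le
n/2-1+4rd$, that is,
\[
n\le16r^3+8r^2+2r .
\]
If $n$ is not divisible by $2^{20}$, then $r\le40$ and $n<2^{20}$. If $n$ is
an odd multiple of $2^j$ with $j\ge20$, then $r\le2j+2$, and the inequality
leaves only $n=2^{20}$. This proves Theorem~\ref{main}.

\begin{rem}
Slices in any Riemannian manifold are cones over foliations of round
spheres. Hence a closed singular Riemannian foliation of a complete
manifold, whose leaf space has no boundary, is orbit-like as soon as its
reduced slices of dimension at most $2^{20}$ are homogeneous.
\end{rem}

\begin{rem}
The size of the constant comes from Lemma~\ref{hspace}, which uses rational
cohomology only. In the regular case, Lytchak and Wilking isolate the
$15$-sphere by means of torsion. It is natural to expect that every
inhomogeneous foliation in Theorem~\ref{main} is the preimage of a foliation
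of $\Sph^8$ under the octonionic Hopf map. We have not proved this.
\end{rem}

\end{document}
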